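\documentclass[a4paper,11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eb}{\bar\eta}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\title[Kawasaki dynamics at phase coexistence]{Relaxation to equilibrium of Kawasaki dynamics at phase coexistence}
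\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Kawasaki dynamics for the Ising lattice gas on $\mathbb Z^2$. At every non-critical temperature, for every external field and in every pure phase, we prove that $\var[P_tu]=C_ut^{-1}+O(t^{-1-\delta})$ for local functions $u$, with an explicit constant $C_u$. We also prove a local limit theorem for the space-time correlations. The result covers the two coexisting phases at all temperatures below the critical one, where strong mixing and the diffusive spectral gap both fail. The proof converts the superpolynomial relaxation of Glauber dynamics into quantitative homogenization of Kawasaki dynamics, by a hole-filling argument.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An excess of a conserved quantity can disappear only by spreading out. A reversible conservative particle system on $\Zd$ should therefore relax at the speed of the heat kernel. For its semigroup $P_t$ and a local function $u$, the expected law is
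\begin{equation}\label{eq.law}
\var[P_tu]=\frac{(\tilde u')^2\chi}{\sqrt{(8\pi t)^d\det\DD}}+o(t^{-d/2}).
\end{equation}
Here $\chi$ is the compressibility, $\DD$ is the diffusion matrix, and $\tilde u'$ is the response of $u$ to a change of density.

This is well understood when the invariant measure is a product. Bertini and Zegarlinski \cite{BZ} found the order $t^{-d/2}$ for symmetric exclusion, and Janvresse, Landim, Quastel and Yau \cite{JLQY} proved \eqref{eq.law} for zero-range processes. Gu and Yang \cite{GY} recently proved it, with a polynomial remainder, for non-gradient exclusion processes reversible under Bernoulli measures, and raised the question of its universality. Their proof builds on the quantitative homogenization theory of Funaki, Gu and Wang \cite{FGW}; see \cite{GYZ,GZ} for later applications of that theory. For Gibbs measures, Cancrini, Cesi and Roberto \cite{CCR} obtained the upper bound $t^{-d/2+\epsilon}$ under a mixing condition of Dobrushin--Shlosman type.

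These works, like the non-gradient method itself \cite{V,VY}, use a spectral gap of order $L^{-2}$ in a box of side $L$, uniformly in the number of particles \cite{LY,CM}. A phase transition destroys this estimate. For the planar Ising model below its critical temperature, the gap can be exponentially small in $L$ \cite{CCM}. The two pure phases lie on the boundary of the coexistence region, so an arbitrarily small change of density can produce a macroscopic droplet. Spohn and Yau \cite{SY} showed that the variational formula for $\DD$ still gives a positive value. We know of no result showing that this value governs the relaxation of a pure phase, or identifying the exponent of that relaxation.

We prove here that \eqref{eq.law} holds for the planar Ising lattice gas at every non-critical temperature, including on the whole coexistence line. The argument uses no canonical ensemble and no information about densities other than that of the phase under study.

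\subsection{Main result}
Let $d\ge2$, and let $\eta\in\{0,1\}^{\Zd}$ denote a configuration. For a nearest-neighbour bond $b$, let $\eta^b$ be $\eta$ with the two values on $b$ exchanged, and put $\pi_bF(\eta)=F(\eta^b)-F(\eta)$. Translations are given by $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xF=F\circ\tau_x$.

Let $H$ be the Hamiltonian of a translation-invariant interaction of finite range. Let $\mu$ be a translation-invariant Gibbs measure for $H$, with expectation $\br{\cdot}$. The main example is the Ising lattice gas,
\begin{equation}\label{eq.ising}
H=-\beta\sum_{\{x,y\}\text{ bond}}\sigma_x\sigma_y-\mathsf h\sum_x\sigma_x,\qquad\sigma_x=2\eta_x-1 .
\end{equation}
Its pure phases $\mu^\pm_{\beta,\mathsf h}$ are distinct exactly when $\beta>\beta_c$ and $\mathsf h=0$. \emph{Kawasaki dynamics} has generator $\cL=\sum_bc_b\pi_b$ and semigroup $P_t=e^{t\cL}$. The following is assumed throughout.

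\begin{hypothesis}\label{hyp.rates}
The rates $c_b$ are strictly positive local functions. They satisfy $c_{b+x}=\tau_xc_b$ and the detailed balance condition $c_b(\eta)=c_b(\eta^b)e^{-\pi_bH(\eta)}$.
\end{hypothesis}

Put $\rho=\br{\eta_0}$ and $\eb_x=\eta_x-\rho$. For a local function $u$, define
\[
\chi:=\sum_x\cov(\eta_0,\eta_x),\qquad\tilde u':=\frac1\chi\sum_x\cov(u,\eta_x).
\]
The diffusion matrix is the symmetric matrix given by the usual variational formula \cite{Spohn}:
\begin{equation}\label{eq.D}
\chi\,\xi\cdot\DD\xi:=\inf_{g\text{ local}}\frac12\sum_{i=1}^d\Big\langle c_{0,e_i}\Big(\xi_i(\eta_0-\eta_{e_i})+\pi_{0,e_i}\sum_x\tau_xg\Big)^2\Big\rangle .
\end{equation}
Its heat kernel is $p_t(x)=((4\pi t)^d\det\DD)^{-1/2}\exp(-x\cdot\DD^{-1}x/4t)$.

\begin{theorem}\label{thm.main}
Let $d=2$, let $H$ be given by \eqref{eq.ising} with $0\le\beta\ne\beta_c$ and $\mathsf h\in\mathbb R$, and let $\mu$ be $\mu^+_{\beta,\mathsf h}$ or $\mu^-_{\beta,\mathsf h}$. Then $0<\chi<\infty$ and $\DD$ is positive definite. There is $\delta>0$ such that, for all local functions $u,v$ and as $t\to\infty$,
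\begin{gather}
\var[P_tu]=\frac{(\tilde u')^2\chi}{8\pi t\sqrt{\det\DD}}+O(t^{-1-\delta}),\label{eq.main1}\\
\Big\|P_tu-\br u-\tilde u'\sum_xp_t(x)\eb_x\Big\|_{L^2(\mu)}=O(t^{-1/2-\delta}),\label{eq.main2}\\
\sup_{x\in\mathbb Z^2}\big|\cov(P_tu,\tau_xv)-\chi\,\tilde u'\,\tilde v'\,p_t(x)\big|=O(t^{-1-\delta}).\label{eq.main3}
\end{gather}
\end{theorem}

\begin{remark}
The conclusion is false at $(\beta,\mathsf h)=(\beta_c,0)$, by a classical variational argument. Take $F=\sum_x\zeta(x/L)\eta_x$ for a smooth bump $\zeta\geq0$. Its Dirichlet form is bounded in $L$, while $\var F\ge cL^{15/4}$ because critical correlations are of order $|x|^{-1/4}$ \cite{MW}. Hence $cL^{15/4}-Ct\le\var[P_tF]\le CL^4\var[P_t\eta_0]$. This gives $\var[P_t\eta_0]\ge ct^{-1/15}$ for $t\geq1$.
\end{remark}

We derive Theorem \ref{thm.main} from a statement valid in every dimension $d\geq2$. Write $A_B$ for conditional expectation under $\mu$ given $(\eta_x)_{x\in B}$, and $\La_R=[-R,R]^d\cap\Zd$. Recall the graphical construction of \emph{heat-bath Glauber dynamics}. Each site has a Poisson clock of rate one. When it rings, the site becomes occupied if and only if a fresh uniform variable is smaller than its conditional probability of occupation.

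\begin{hypothesis}\label{hyp.mix}
There is a nonincreasing function $\varepsilon$, decaying faster than every power, with the following two properties.
\begin{itemize}
\item[(M)] \emph{Averaged conditional mixing.} Let $S$ be finite, $R\ge1$ and $\Delta=S+\La_R$. For every $B\subset\Zd$ and every function $f$ of $(\eta_x)_{x\in S}$,
\[
\big\langle|A_{B\cup\Delta^c}f-A_{B\cap\Delta}f|\big\rangle\le|S|\,\varepsilon(R)\,\|f\|_\infty .
\]
\item[(G)] \emph{Coalescence of Glauber dynamics.} Take two initial configurations of law $\mu$, coupled arbitrarily. Run them with the same graphical construction, independent of both. Then they disagree at the origin at time $s\geq1$ with probability at most $\varepsilon(s)$.
\end{itemize}
\end{hypothesis}

Both conditions involve only configurations that are typical for $\mu$, which is why they can hold at coexistence. For $k\in[-\pi,\pi]^d$, define
\begin{equation}\label{eq.fiber}
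\br{f,g}_k:=\sum_xe^{ik\cdot x}\cov(\tau_xf,\bar g),\qquad\|f\|_k^2:=\br{f,f}_k .
\end{equation}

\begin{theorem}\label{thm.fourier}
Let $d\ge2$ and assume Hypothesis \ref{hyp.mix}. Then $0<\chi<\infty$ and $\DD$ is positive definite. There is $\delta>0$ such that, for every local function $u$,
\begin{equation}\label{eq.fourier}
\big\|P_tu-\tilde u'e^{-tk\cdot\DD k}\,\eb_0\big\|_k^2\le\frac{C(u)\,t^{-\delta}}{1+t|k|^2}\qquad\text{for all }t\ge1,\ k\in[-\pi,\pi]^d.
\end{equation}
If $d=2$, then \eqref{eq.main1}--\eqref{eq.main3} hold with a smaller $\delta$.
\end{theorem}

For $d\ge3$, the bound \eqref{eq.fourier} identifies the diffusive limit of the structure function, but it is too weak at high frequencies to imply \eqref{eq.law}. We verify (G) at coexistence only for $d=2$, and we do not treat $\beta=\beta_c$ with $\mathsf h\neq0$.

\subsection{Sketch of the proof}
For small $k$, we construct a corrected plane wave $\varphi$ and write
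\begin{equation}\label{eq.decomp}
\boxed{P_tu=\underbrace{P_t(u-\tilde u'\varphi)}_{\text{Boltzmann--Gibbs}}+\underbrace{\tilde u'(P_t-e^{-tk\cdot\DD k})\varphi}_{\text{homogenization}}+\underbrace{\tilde u'e^{-tk\cdot\DD k}\varphi}_{\text{heat equation}}.}
\end{equation}
Three ingredients are needed.

\subsubsection{A Poincar\'e inequality}
We allow errors that are superpolynomially small, as in the weak Poincar\'e inequalities of \cite{RW}. Even so, the main constant must be $CL^2$ with no logarithmic loss, although droplets of logarithmic size are present. We reveal the sites one at a time, following Lu and Yau \cite{LY}, and bound each increment by Glauber gradients with random weights. A moving-particle estimate in the spirit of \cite{SY} averages the weights out. The total mass is then handled by subtracting a quadratic polynomial at each scale.

\subsubsection{Hole filling}
Given $g$, we build a local function of comparable energy that cannot be distinguished from $g$ by test functions of smaller range. Conditioning on a box and averaging over its size is Varadhan's device for closed forms \cite{V,VY}. We use \emph{signed} weights, which cancel the boundary terms exactly. An approximation of a resolvent can then be improved by a fixed factor whenever its range is multiplied by five. This is a form of Widman's hole filling \cite{W}, and it gives a polynomial rate. It takes the place of the subadditive scheme of \cite{AKM,FGW}, and also of the regularization step of \cite{JLQY,GY}.

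\subsubsection{Two-scale expansion}
The resulting correctors make $\varphi$ an approximate eigenfunction, and the spectral theorem bounds the terms in \eqref{eq.decomp}. This step adapts the two-scale expansions of \cite{ZP,GY}.

\subsection{Organization of the paper}
Section \ref{sec.pre} fixes the notation. Sections \ref{sec.P}, \ref{sec.H} and \ref{sec.S} treat the three ingredients under Hypothesis \ref{hyp.mix}, and end with the proof of Theorem \ref{thm.fourier}. Section \ref{sec.I} verifies that hypothesis for the planar Ising model.

\section{Preliminaries}\label{sec.pre}

\subsection{Notations}
\subsubsection{Geometry and function spaces}
Distances on $\Zd$ are taken in the supremum norm, and $\La_R(x)=x+\La_R$. The functions depending only on the sites in $\La$ form the space $\F(\La)$. We write $\|\cdot\|_p$ for the norm of $L^p(\mu)$, and $\|\cdot\|=\|\cdot\|_2$. Set $A_L=A_{\La_L}$ and
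\[
Z_N=\sum_{x\in\La_N}\eb_x,\qquad\cE_\La(F)=\frac12\sum_{b\subset\La}\br{c_b|\pi_bF|^2},\qquad D_xF(\eta)=F(\eta^{x,1})-F(\eta^{x,0}),
\]
where $\eta^{x,a}$ is $\eta$ with the value $a$ at $x$.

\subsubsection{The Gibbs property}
Let $\mathbf r$ bound the ranges of the interaction and of the rates. A site or bond is \emph{interior} to $B$ if its $\mathbf r$-neighbourhood lies in $B$. We use two standard facts. First, changing a bounded number of sites changes probabilities by a bounded factor (\emph{finite energy}). Second, $D_x$, $\pi_b$ and multiplication by $c_b$ commute with $A_B$ when $x$ and $b$ are interior to $B$.

\subsubsection{Conventions on errors}
From now on $t$ is a large parameter, and $O(t^{-\infty})$ means $O(t^{-n})$ for every $n$. In the following definitions, $a>0$ is an arbitrary fixed exponent. A \emph{scale} is an integer in $[t^a,t^{1/a}]$. A function $g$ is \emph{tempered} if $\|g\|_\infty\le t^{1/a}$ and, for each $n\ge t^{1/a}$, it is within $e^{-\sqrt n}$ of $\F(\La_n)$ in the uniform norm. We write
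\[
X\lesssim Y\ \text{ for }\ X\le CY+O(t^{-\infty}),\qquad X\approx Y\ \text{ for }\ \|X-Y\|=O(t^{-\infty}).
\]
The error terms are uniform for given $a$. The constant $C$ in $\lesssim$ does not depend on $a$.

\subsection{Consequences of mixing}
Taking $B=\emptyset$ in (M) gives
\begin{equation}\label{eq.cov}
|\cov(f,g)|\le|S|\,\varepsilon(R)\|f\|_\infty\|g\|_\infty,\qquad f\in\F(S),\quad g\in\F((S+\La_R)^c).
\end{equation}
Hence $\chi<\infty$ and $\|\eb_0\|_k^2=\chi+O(|k|^2)$. Conditioning on the complement of a sparse sublattice shows that $\var Z_N\ge cN^d$, so $\chi>0$.

\begin{lemma}\label{lem.mom}
Let $\ell\ge1$, and let $f_x\in\F(\La_\ell(x))$, $x\in W$, be centered with $|f_x|\le1$. Then $\|\sum_{x\in W}f_x\|_{2p}\le C_p\,\ell^d|W|^{1/2}$ for every integer $p\geq1$.
\end{lemma}
\begin{proof}
Expand the moment of order $2p$. For a $2p$-tuple of sites, let $R$ be the largest distance from one entry to the set of the other entries. For $R_0\geq1$, at most $C|W|^pR_0^{2pd}$ tuples have $R\le R_0$. A tuple with $R\ge4\ell$ contributes at most $C\ell^d\varepsilon(R/4)$, by \eqref{eq.cov}. Summing over $R$ gives the claim.
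\end{proof}

\subsection{Fourier decomposition}
Call $g$ \emph{quasi-local} if its uniform distance to $\F(\La_n)$ is $O(n^{-\infty})$. By finite speed of propagation \cite[Chapter I]{L}, this class is stable under $\cL$, $P_s$ and the resolvents. For the same reason, $(t^{-1}-\cL)^{-1}f$ is tempered when $f$ is local with range and supremum polynomial in $t$.

On quasi-local functions, the series \eqref{eq.fiber} converges absolutely. It is the limit of the normalized covariances of the sums $\sum_{x\in\La_N}e^{ik\cdot x}\tau_xf$ and $\sum_{x\in\La_N}e^{ik\cdot x}\tau_xg$. It is therefore a nonnegative Hermitian form. On the associated Hilbert space, $P_s$ is a self-adjoint contraction semigroup whose generator extends $\cL$. We write $\equiv$ for equality in this space. Constants vanish there, and $\tau_xf\equiv e^{-ik\cdot x}f$. Moreover,
\begin{equation}\label{eq.planch}
\cov(f,\bar g)=\int_{[-\pi,\pi]^d}\br{f,g}_k\,\frac{dk}{(2\pi)^d}.
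\end{equation}

Introduce the formal sums $\Gamma_kg=\sum_xe^{ik\cdot x}(\tau_xg-\br g)$ and $\ell_\xi=\sum_x(\xi\cdot x)\eta_x$. Their energy per site is
\[
\sE(X,Y)=\frac12\sum_{i=1}^d\big\langle c_{0,e_i}\,\pi_{0,e_i}X\,\overline{\pi_{0,e_i}Y}\big\rangle,\qquad\sE(X)=\sE(X,X).
\]
Detailed balance and translation invariance give
\begin{equation}\label{eq.ids}
\br{-\cL f,g}_k=\sE(\Gamma_kf,\Gamma_kg),\qquad\br{f,g}_k=\br{f\,\overline{A_L\Gamma_kg}}\quad\text{if }f\in\F(\La_L).
\end{equation}

Let $g$ be tempered and $L$ a scale. We may replace $g$ by a local approximation and restrict the sum $\Gamma_kg$ to a box of polynomial size. By \eqref{eq.cov}, this changes $A_L\Gamma_kg$, and $\pi_b\Gamma_kg$ for $b\subset\La_L$, by $O(t^{-\infty})$ in $L^2$. We do so without further mention, and regard $A_L\Gamma_kg$ as tempered. For tempered $f\in\F(\La_L)$ we have
\begin{equation}\label{eq.L2}
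\|f\|_k^2\lesssim L^d\|f\|^2,\qquad\|A_L\Gamma_kg\|^2\lesssim L^d\|g\|_k^2 .
\end{equation}
The first bound follows from \eqref{eq.cov}, and the second from the first by duality in \eqref{eq.ids}.

Finally, define the dual norms
\[
\|g\|_{k,+}^2=\sE(\Gamma_kg)+t^{-1}\|g\|_k^2,\qquad\|f\|_{k,-}^2=\br{(t^{-1}-\cL)^{-1}f,f}_k .
\]

\section{A Poincar\'e inequality without spectral gap}\label{sec.P}

Define the \emph{total influence}
\[
\cI_L(F):=\sum_{x\in\La_L}\ \max_{B:\,x\in B\subset\La_L}\|D_xA_BF\|^2 .
\]
It depends only on $A_LF$. When the sites of $\La_L$ are revealed one at a time, the martingale increments have the form $(\eta_x-A_{B\setminus\{x\}}\eta_x)D_xA_BF$. Thus
\begin{equation}\label{eq.varI}
\var[A_LF]\le\cI_L(F).
\end{equation}
The goal of this section is the following estimate.

\begin{proposition}\label{prop.P}
Let $L\le t$ be a scale, $g$ a tempered function and $k\in[-\pi,\pi]^d$. There is a function
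\[
\Psi=\sum_N\big(a_{N,0}+a_{N,1}Z_N+a_{N,2}Z_N^2\big),\qquad|a_{N,j}|\le t^C(1+\|g\|_k),
\]
where $N$ runs over $O(\log t)$ integers in $[2L,Ct]$, such that $G=A_L(\Gamma_kg-\Psi)$ satisfies
\[
\|G\|^2+\cI_L(G)\lesssim L^{d+2}\|g\|_{k,+}^2 .
\]
\end{proposition}

\subsection{Moving a particle}

\begin{lemma}\label{lem.move}
For every cube $W$ of side $n$ and every bounded $F$,
\[
\frac1{|W|}\sum_{y,z\in W}\big\langle(1-\eta_y)(1-\eta_z)|D_yF-D_zF|^2\big\rangle\le Cn^2\cE_W(F)+O(n^{-\infty})\|F\|_\infty^2 .
\]
\end{lemma}
\begin{proof}
Join $y$ to $z$ by the path $y=x_0,\dots,x_m=z$ that adjusts the coordinates in order, and put $b_i=\{x_i,x_{i+1}\}$. Suppose that $y$ and $z$ are vacant. If $x_j$ and $x_{j'}$ are consecutive vacant sites on the path, call $j'-j$ a \emph{gap}, and set
\[
\eta^{(i)}=\eta+\delta_{x_j}+\delta_{x_{j'}}-\delta_{x_i},\qquad j\le i<j'.
\]
Telescoping gives
\[
D_yF(\eta)-D_zF(\eta)=F(\eta+\delta_y)-F(\eta+\delta_z)=\sum_{i<m}\pi_{b_i}F(\eta^{(i)}).
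\]

Let $m_i(\zeta)$ be the number of sites in the longest arc of the path through $x_i$ on which $\zeta$ has no vacancy other than $x_i$. Under $\eta\mapsto\eta^{(i)}$, a configuration $\zeta$ has at most $m_i(\zeta)^2$ preimages, and each differs from $\zeta$ at no more than three sites. By finite energy,
\[
\big\langle(1-\eta_y)(1-\eta_z)\,m_i(\eta^{(i)})^{-2}|\pi_{b_i}F(\eta^{(i)})|^2\big\rangle\le C\|\pi_{b_i}F\|^2 .
\]

Next, $m_i(\eta^{(i)})$ is at most one plus the sum of three consecutive gaps. So $\sum_im_i(\eta^{(i)})^2$ is at most a constant times the sum of the cubes of the gaps. There are at most $dn$ gaps, and by finite energy they are dominated by independent geometric variables. The sum is therefore at most $Cn$ outside an event of probability $O(n^{-\infty})$. By Cauchy--Schwarz, the term $(y,z)$ in the statement is at most $Cn\sum_i\|\pi_{b_i}F\|^2+O(n^{-\infty})\|F\|_\infty^2$. Each bond lies on at most $Cn^{d+1}$ paths, and the lemma follows.
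\end{proof}

\subsection{The influence of one site}

\begin{lemma}\label{lem.infl}
For every scale $L$ and tempered $F$,
\[
\cI_L(F)\lesssim\sum_{x\in\La_{2L}}\|D_xA_{3L}F\|^2+L^2\cE_{\La_{2L}}(F).
\]
\end{lemma}
\begin{proof}
By Jensen's inequality we may assume that $F=A_{3L}F$. Let $\ell=\lfloor L^{1/(20d)}\rfloor$. Below, $R$ and $S$ run over powers of two up to $R_*$, the largest one with $3R_*^2+\mathbf r\le\ell$. Fix $x\in\La_L$ and a maximizing set $B$, and put $B'=B\setminus\{x\}$.

\emph{Step 1: reduction to local resampling.}
Let $p=A_{B'}\eta_x$, which is bounded away from $0$ and $1$. Then
\[
p(1-p)D_xA_BF=A_{B'}[(\eta_x-p)F].
\]
Let $E_R=A_{B'\cup\La_R(x)^c}$, let $E_{1/2}$ be the identity, and set $h_R=(E_{R/2}-E_R)\eta_x$. We have $E_Rh_R=0$. By (M), $\|E_R\eta_x-p\|_1\le2\varepsilon(R)$. Hence $\eta_x-p\approx\sum_Rh_R$, and the function $v_R=E_R[h_R^2]\in[0,1]$ has mean $O(R^{-\infty})$.

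Let $\eta$ have law $\mu$, and obtain $\eta'$ by resampling it in $\La_R(x)\setminus B'$. Apply Cauchy--Schwarz to $E_R[h_RF]$, and then to the sum over $R$. This gives
\begin{equation}\label{eq.resample}
\|D_xA_BF\|^2\lesssim\sum_RR\;\mathbb E\big[v_R(\eta)\,|F(\eta)-F(\eta')|^2\big].
\end{equation}
The pair $(\eta,\eta')$ is exchangeable, and $v_R(\eta)=v_R(\eta')$.

\emph{Step 2: Glauber paths.}
For $S\ge R$, run Glauber dynamics from $\eta$ and $\eta'$ for time $S$, with the same graphical construction, using only the clocks in $\La_{3S^2}(x)$. Let $Q^S_s$ be the semigroup of this restricted dynamics; it is reversible for $\mu$. Let $\mathsf q_S(\eta,\eta')$ be the probability that the two final configurations differ.

With probability $1-O(S^{-\infty})$, no chain of updates travels a distance $S^2/2$ from any site of this box before time $S$. In that case the two copies agree outside $\La_{2S^2}(x)$, and inside it they agree with the unrestricted dynamics. By (G) and a union bound, $\mathbb E\,\mathsf q_S=O(S^{-\infty})$.

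Set $\mathsf q_{R/2}=1$. Telescoping gives $1\le\sum_{S\ge R}\mathsf q_{S/2}(1-\mathsf q_S)+\mathsf q_{R_*}$. On the event of coalescence we compare both values of $F$ with the common final value, so
\[
(1-\mathsf q_S)|F(\eta)-F(\eta')|^2\le2\Theta_S(\eta)+2\Theta_S(\eta').
\]
Here $\Theta_S(\eta)$ is the mean square increment of $F$ over time $S$ for the restricted dynamics started at $\eta$. By Dynkin's formula,
\[
\Theta_S\le CS^{2d+1}\int_0^SQ^S_s\Big[\sum_{y\in\La_{3S^2}(x)}|D_yF|^2\Big]ds .
\]

Put $v_{R,S}(\eta)=v_R(\eta)\,\mathbb E[\mathsf q_{S/2}\mid\eta]$. This function belongs to $\F(\La_\ell(x))$, takes values in $[0,1]$, and has mean $O(S^{-\infty})$. Insert the last estimates in \eqref{eq.resample}, and use exchangeability and reversibility. We obtain $\|D_xA_BF\|^2\lesssim\sum_y\br{\omega_{x,y}|D_yF|^2}$, where
\[
\omega_{x,y}=\sum_{R\le S}\mathbf 1_{\{|x-y|\le3S^2\}}\,S^{2d+2}\int_0^SQ^S_sv_{R,S}\,ds .
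\]
Now sum over $x$, and put $\omega_y=\sum_x\omega_{x,y}$. Then
\begin{equation}\label{eq.weights}
\cI_L(F)\lesssim\sum_{y\in\La_{L+\ell}}\br{\omega_y|D_yF|^2},\qquad\omega_y\in\F(\La_{2\ell}(y)),\quad0\le\omega_y\le C\ell^{2d+2},\quad\br{\omega_y}\le C .
\end{equation}

\emph{Step 3: removal of the weights.}
The function $D_yF$ does not depend on $\eta_y$. By finite energy, we may replace $\omega_y$ by $(1-\eta_y)(\omega_y(\eta^{y,0})+\omega_y(\eta^{y,1}))$. Thus we may assume, in addition to \eqref{eq.weights}, that $\omega_y=0$ when $\eta_y=1$.

Cover $\La_{L+\ell}$ by disjoint cubes $W\subset\La_{2L}$ of side $\lfloor\sqrt L\rfloor$. We have $\ell^{3d+2}\le L^{1/5}$ and $|W|^{1/2}\geq cL^{1/2}$. By Lemma \ref{lem.mom}, outside an event of probability $O(t^{-\infty})$, each cube has at least $c|W|$ vacancies and satisfies $\sum_{y\in W}\omega_y\le C|W|$. When this holds,
\[
\sum_{y\in W}\omega_y|D_yF|^2\le C\sum_{z\in W}|D_zF|^2+\frac{C\ell^{2d+2}}{|W|}\sum_{y,z\in W}(1-\eta_y)(1-\eta_z)|D_yF-D_zF|^2 .
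\]
Apply Lemma \ref{lem.move}, note that $\ell^{2d+2}L\le L^2$, and sum over $W$.
\end{proof}

\subsection{Removal of the total mass}

\begin{lemma}\label{lem.step}
There is a constant $C_0$ with the following property. Fix an integer $K\ge2000$. Let $L$ be a scale, $N=KL$, and $F\in\F(\La_N)$ tempered. Then there is $\Phi=a_0+a_1Z_N+a_2Z_N^2$, with $|a_j|\le C_0N^{-jd/2}\|F\|$, such that $G=A_L(F-\Phi)$ satisfies
\[
\|G\|^2+\cI_L(G)\le C_0K^{-3d}\|F\|^2+C_0N^2\cE_{\La_{N/2}}(F)+O(t^{-\infty}).
\]
\end{lemma}
\begin{proof}
All constants below are independent of $K$.

\emph{Step 1: derivatives in the mass.}
Let $N_j=\lfloor N/4^j\rfloor$. For $j=1,2,3$, choose a cube $W_j\subset\La_{2N_j}\setminus\La_{3N_j/2}$ of side at least $cN$. Let $n_j$ be its number of vacancies. Let $\mathsf p_jF$ be the average of $D_yF$ over the vacant sites $y\in W_j$, with $\mathsf p_jF=0$ if $n_j=0$. Define
\[
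F_0=F,\qquad F_j=A_{N_j}[\mathsf p_jF_{j-1}].
\]
Let $\varrho_y$ be the ratio of the conditional probabilities of $\eta_y=0$ and of $\eta_y=1$, given all other sites. Changing variables at $y$ gives
\[
F_j=A_{N_j}[s_jF_{j-1}],\qquad s_j=\frac{\sum_{y\in W_j}\eta_y\varrho_y}{n_j+1}-\mathbf 1_{\{n_j>0\}} .
\]
The local function $\eta_y\varrho_y-(1-\eta_y)$ is centered. Also $n_j\geq cN^d$ outside an event of probability $O(N^{-\infty})$. So Lemma \ref{lem.mom} gives $\|s_j\|_4\le CN^{-d/2}$.

By (M), $A_{N_j}[s_j^2]\approx\br{s_j^2}$. For $b\subset\La_{N_j/2}$ we have $\pi_bF_j=A_{N_j}[s_j\pi_bF_{j-1}]$. The conditional Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{eq.Fj}
\|F_j\|^2\lesssim N^{-jd}\|F\|^2,\qquad\cE_{\La_{N_j/2}}(F_j)\lesssim N^{-jd}\cE_{\La_{N/2}}(F).
\end{equation}

\emph{Step 2: the polynomial.}
We have $\br{F_1}=\br{s_1F}$ and $\br{F_2}=\br{s_1s_2F}$. Hence the coefficients
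\[
a_2=\tfrac12\br{F_2},\qquad a_1=\br{F_1}-a_2,\qquad a_0=\br F-a_2\br{Z_N^2}
\]
obey the stated bounds, and $\|\Phi\|\le C\|F\|$. Applying the linear maps of Step 1 to $\Phi$ gives $\Phi_1\approx a_1+a_2(2A_{N_1}Z_N+1)$ and $\Phi_2\approx2a_2$. Moreover $\pi_b\Phi=0$ for $b\subset\La_N$. Replacing $F$ by $F-\Phi$, we may therefore assume that $\br{F_j}\approx0$ for $j=0,1,2$.

\emph{Step 3: three applications of Lemma \ref{lem.infl}.}
Let $M$ be a scale with $3M\le N_j$. For $x\in\La_{2M}$,
\[
(1-\eta_x)\big(D_xA_{3M}F_{j-1}-A_{3M}F_j\big)=A_{3M}\big[(1-\eta_x)(D_x-\mathsf p_j)F_{j-1}\big].
\]
By Lemma \ref{lem.move} in the cube $\La_{2N_j}$, the squared norms of the right side have sum $\lesssim N^2\cE_{\La_{N_{j-1}/2}}(F_{j-1})$. Finite energy, Lemma \ref{lem.infl} and \eqref{eq.Fj} now give
\[
\cI_M(F_{j-1})\lesssim M^d\|A_{3M}F_j\|^2+N^{2-(j-1)d}\cE_{\La_{N/2}}(F).
\]
Use this with $(j,M)=(1,L),(2,3L),(3,9L)$. For $j=1,2$ we have $\|A_{3M}F_j\|^2\lesssim\cI_{3M}(F_j)$, by \eqref{eq.varI} and Step 2. Thus
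\[
\cI_L(F)\lesssim L^{3d}\|F_3\|^2+N^2\cE_{\La_{N/2}}(F).
\]
We conclude by \eqref{eq.Fj} and \eqref{eq.varI}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.P}]
Since $d\ge2$, we can fix $K\geq2000$ with $C_0K^{2-2d}\le1/2$. Let $L_i=K^iL$, and let $I\ge1$ be minimal with $L_I\ge\sqrt t$. Put
\[
G_I=A_{L_I}\Gamma_kg,\qquad G_{i-1}=A_{L_{i-1}}(G_i-\Phi^{(i)}),
\]
where $\Phi^{(i)}$ is given by Lemma \ref{lem.step}. Let $\Psi=\sum_i\Phi^{(i)}$, so that $G=G_0$.

We have $\|G_{i-1}\|\le C\|G_i\|$ and $I=O(\log t)$. Together with \eqref{eq.L2}, this gives the bound on the coefficients and shows that all the $G_i$ are tempered with the same exponent. For $b\subset\La_{L_i/2}$ we have $\pi_bG_i=A_{L_i}\pi_b\Gamma_kg$. Hence $\cE_{\La_{L_i/2}}(G_i)\lesssim L_i^d\,\sE(\Gamma_kg)$, and
\[
\frac{\|G_{i-1}\|^2+\cI_{L_{i-1}}(G_{i-1})}{L_{i-1}^{d+2}}\le\frac12\,\frac{\|G_i\|^2}{L_i^{d+2}}+C\,\sE(\Gamma_kg)+O(t^{-\infty}).
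\]
Finally $L_I^{-d-2}\|G_I\|^2\lesssim t^{-1}\|g\|_k^2$ by \eqref{eq.L2}. Iterating from $i=I$ to $i=1$ proves the proposition.
\end{proof}

\section{Hole filling}\label{sec.H}

Call a local function \emph{conservative} if it is a finite sum $\sum_bc_b\pi_bf_b$ with $f_b$ local. When we speak of a conservative element of $\F(\La_L)$, the bonds are required to lie in $\La_L$. Such a function is orthogonal to every function of $Z_N$, for $N\geq L$. The main result of this section approximates resolvents by functions whose range is far below the diffusive length.

\begin{proposition}\label{prop.H}
There is $\alpha\in(0,1/4]$ such that the following holds with $\gamma=\alpha/4$. Let $f$ be a fixed centered local function, and $\phi=(t^{-1}-\cL)^{-1}f$. Suppose either that $k=0$ and $f$ is conservative, or that $|k|\ge t^{-\gamma}$. Then, for large $t$, there is a centered $\psi\in\F(\La_{t^{1/4}})$ with $\|\psi\|_\infty\le t^C$ and
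\[
\|\phi-\psi\|_{k,+}^2+t^{-1}\|\phi\|_k^2\le Ct^{-\alpha}.
\]
The constant $C$ may depend on $f$, but not on $k$.
\end{proposition}

\subsection{A localization operator}
Let $L$ be a scale. Fix a nonzero smooth function $\zeta\ge0$ with support in $(3,4)$, and set
\[
\zeta_L(n)=\frac{\zeta(n/L)}{\sum_j\zeta(j/L)},\qquad m(n)=\frac{\zeta_L(n-1)-\zeta_L(n)}2 .
\]
For $\bn\in([3L,4L]\cap\mathbb Z)^d$, let $Q_\bn$ be the lattice box $\prod_i[-n_i,n_i]$, and let $m(\bn)=\prod_im(n_i)$. Then $|m(\bn)|\le CL^{-2d}$. Define
\[
T:=\sum_\bn m(\bn)A_{Q_\bn},\qquad\theta(P,x):=\sum_\bn m(\bn)\mathbf 1_{\{(Q_\bn-x)\cap\La_{2L}=P\}},
\]
where $P$ is a nonempty box. We have $\theta(P,x)=0$ for $x\notin\La_{6L}$, and $\sum_{P,x}|\theta(P,x)|\le C$.

The function $\theta$ is a product over coordinates. In one coordinate, it equals
\begin{itemize}
\item $\frac12\zeta_L(2L-1+|x|)$ if $P=[-2L,2L]$;
\item $m(x+j)$ if $P=[-2L,j]$ is a proper subinterval;
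\item $m(-x-j)$ if $P=[j,2L]$ is a proper subinterval.
\end{itemize}
The first function has sum one and the others have sum zero. All are smooth on the scale $L$. Hence, using summation by parts for the second claim,
\begin{equation}\label{eq.theta}
\sum_x\theta(P,x)=\mathbf 1_{\{P=\La_{2L}\}},\qquad\sum_xe^{ik\cdot x}\theta(P,x)\approx0\quad\text{if }L|k|\ge t^a .
\end{equation}

For a centered tempered $f\in\F(\La_L)$, put
\[
f_k^\sharp:=\sum_{P,x}e^{ik\cdot x}\theta(P,x)\,\tau_xA_Pf\ \in\F(\La_{4L}).
\]
By (M), $A_Q\tau_xf\approx A_{Q\cap\La_{2L}(x)}\tau_xf$ for every $Q=Q_\bn$, and the errors are summable in $x$. Together with \eqref{eq.theta}, this gives
\begin{equation}\label{eq.sharp}
T\Gamma_kf\approx f_k^\sharp,\qquad\|f_k^\sharp-f\|_k=0,\qquad\|f_k^\sharp\|_\infty\le C\|f\|_\infty .
\end{equation}

\begin{lemma}\label{lem.loc}
Let $L\le t/5$ be a scale and $g$ a tempered function. Let $\Psi$ be given by Proposition \ref{prop.P} at scale $5L$, and put $h=T(\Gamma_kg-\Psi)\in\F(\La_{4L})$. For every $k'\in[-\pi,\pi]^d$,
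\begin{equation}\label{eq.loc1}
\sE(\Gamma_{k'}h)+L^{-2}\|h\|_{k'}^2\lesssim\|g\|_{k,+}^2 .
\end{equation}
Let $f\in\F(\La_L)$ be centered and tempered. Suppose either that $k'=0$ and $f$ is conservative, or that $L|k'|\ge t^a$. Then
\begin{equation}\label{eq.loc2}
\br{f,h}_{k'}\approx\br{f_{k'}^\sharp,g}_k .
\end{equation}
In particular, if $k'=k$, then $\br{f,h}_k\approx\br{f,g}_k$.
\end{lemma}
\begin{proof}
Write $h=TG$, where $G=A_{5L}(\Gamma_kg-\Psi)$.

\emph{Step 1: the energy.}
We have $\|h\|\le CL^{-d}\|G\|$. So \eqref{eq.L2} and Proposition \ref{prop.P} give the bound on $\|h\|_{k'}$. By the triangle inequality,
\[
\sE(\Gamma_{k'}h)^{1/2}\le C\sum_\bn|m(\bn)|\sum_b\|\pi_bA_{Q_\bn}G\| .
\]
If $b$ is interior to $Q_\bn$, then $\pi_bA_{Q_\bn}G=A_{Q_\bn}\pi_b\Gamma_kg$. The total contribution of these bonds is $\lesssim\sE(\Gamma_kg)^{1/2}$.

For the other bonds, use $\|\pi_{x,y}F\|\le C(\|D_xF\|+\|D_yF\|)$, which follows from finite energy. Only sites of $Q_\bn$ within distance $\mathbf r+1$ of its complement contribute. A given site has this property for at most $CL^{d-1}$ values of $\bn$. These bonds therefore contribute at most
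\[
CL^{-d-1}\sum_{x\in\La_{4L}}\max_{x\in B\subset\La_{5L}}\|D_xA_BG\|\le CL^{-1-d/2}\,\cI_{5L}(G)^{1/2}\lesssim\|g\|_{k,+}.
\]

\emph{Step 2: the pairing.}
Since $T$ is symmetric, \eqref{eq.sharp} and \eqref{eq.ids} give
\[
\br{f,h}_{k'}\approx\br{f_{k'}^\sharp\,\bar G}\approx\br{f_{k'}^\sharp,g}_k-\br{f_{k'}^\sharp\,\bar\Psi}.
\]
Let $f'$ be centered and tempered, with $f'$ and $\tau_xf'$ in $\F(\La_{4L})$, and let $N\in[10L,Ct]$. Expand $\br{f'Z_N}$ and $\br{f'Z_N^2}$ as sums over sites. By \eqref{eq.cov}, a term containing a site farther than $L$ from the support of $f'$ is $O(t^{-\infty})$. The sum of the remaining terms is unchanged when $f'$ is replaced by $\tau_xf'$. Thus $\br{\tau_xf'\,\bar\Psi}\approx\br{f'\bar\Psi}$, and
\[
\br{f_{k'}^\sharp\,\bar\Psi}\approx\sum_P\br{A_Pf\,\bar\Psi}\sum_xe^{ik'\cdot x}\theta(P,x).
\]
By \eqref{eq.theta}, this is $O(t^{-\infty})$ when $L|k'|\ge t^a$. When $k'=0$ it equals $\br{f\bar\Psi}$, which vanishes for conservative $f$.
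\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition \ref{prop.H}]
For now, let $\gamma\in(0,1/16]$ be arbitrary. Put $L_j=5^j\lceil t^{2\gamma}\rceil$, and let $J$ be the last index with $L_J\le t^{1/4}$. By Lemma \ref{lem.loc}, there is $C_1\ge1$, independent of $\gamma$, such that $\|h\|_{k,+}^2\le C_1\|g\|_{k,+}^2+O(t^{-\infty})$ at all these scales. Starting from $\psi_0=0$, define
\[
g_j=\phi-\psi_j,\qquad y_j=\|g_j\|_{k,+},\qquad\psi_{j+1}=\psi_j+C_1^{-1}h_j .
\]
Here $h_j$ is the localization of $g_j$ at scale $L_j$, slightly modified in Step 1. Each $\psi_j$ is centered, because $\sum_\bn m(\bn)=0$. Both $\psi_j$ and $\cL\psi_j$ belong to $\F(\La_{L_j})$.

By Lemma \ref{lem.loc}, $y_0^2=\br{f,\phi}_k\approx\br{f,h_0}_k$, and this is $\lesssim L_0y_0$ in modulus. Hence $M:=1+y_0\le Ct^{2\gamma}$. We show by induction that $y_j\le M$ and that the $\psi_j$ are tempered with a common exponent.

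\emph{Step 1: uniform bounds.}
In $T\Gamma_k\phi-T\Gamma_k\psi_j-T\Psi$, replace the middle term by $(\psi_j)_k^\sharp$, and call the result $h_j$. By \eqref{eq.sharp}, the conclusions of Lemma \ref{lem.loc} are unaffected. Since $\|g_j\|_k\le\sqrt t\,M$, the other two terms are bounded by $t^C$, with $C$ independent of $j$. Therefore
\[
\|\psi_{j+1}\|_\infty\le C\|\psi_j\|_\infty+t^C .
\]
There are $O(\log t)$ steps, so these norms are bounded by a fixed power of $t$. By \eqref{eq.loc1}, we also have $\|\psi_j\|_k\le CL_jM$.

\emph{Step 2: contraction.}
Let $(\cdot,\cdot)$ be the inner product of $\|\cdot\|_{k,+}$. The equation for $\phi$ gives
\[
(g_j,g_j-h_j)=\br{f+\cL\psi_j,\,g_j-h_j}_k-t^{-1}\br{\psi_j,\,g_j-h_j}_k .
\]
The function $f+\cL\psi_j\in\F(\La_{L_j})$ is centered, and it is conservative if $f$ is. So the first term is $O(t^{-\infty})$ by Lemma \ref{lem.loc}. The second is at most $Ct^{-1/2}\|\psi_j\|_k\,y_j+O(t^{-\infty})$ in modulus. Expanding $\|g_j-C_1^{-1}h_j\|_{k,+}^2$ and using Young's inequality, we obtain
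\[
y_{j+1}^2\le\Big(1-\frac1{2C_1}\Big)y_j^2+Ct^{-1/2}M^2 .
\]
For large $t$ this gives $y_{j+1}\le M$, which closes the induction.

Since $5^J\ge ct^{1/8}$, iteration yields $y_J^2\le CM^2t^{-2\alpha}$ for some $\alpha\in(0,1/4]$ depending only on $C_1$. Moreover,
\[
t^{-1}\|\phi\|_k^2\le2y_J^2+2t^{-1}\|\psi_J\|_k^2\le CM^2t^{-2\alpha}.
\]
Now choose $\gamma=\alpha/4$, so that $M^2\le Ct^\alpha$, and take $\psi=\psi_J$.
\end{proof}

\subsection{Local correctors}
Let $J_i=c_{0,e_i}(\eta_0-\eta_{e_i})=c_{0,e_i}\pi_{0,e_i}\eta_{e_i}$ be the current, which is conservative. By detailed balance,
\begin{equation}\label{eq.current}
\sE(\ell_\xi+\Gamma_0\psi,\Gamma_0g)=-\br{\xi\cdot J+\cL\psi,\,g}_0 .
\end{equation}

\begin{corollary}\label{cor.corr}
The matrix $\DD$ is positive definite. For every large $L$, there are centered functions $\psi_1,\dots,\psi_d\in\F(\La_{L/2})$, bounded by $L^C$, with the following property. For $\xi\in\mathbb C^d$, let $X_\xi=\ell_\xi+\Gamma_0(\xi\cdot\psi)$. Then, for every local $g$,
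\begin{equation}\label{eq.corr}
|\sE(X_\xi,\Gamma_0g)|\le CL^{-\alpha}|\xi|\,\sE(\Gamma_0g)^{1/2},\qquad|\sE(X_\xi,\ell_\xi)-\chi\,\bar\xi\cdot\DD\xi|\le CL^{-\alpha}|\xi|^2 .
\end{equation}
\end{corollary}
\begin{proof}
Fix a real $\xi$ and a local $g$. Apply Lemma \ref{lem.move} in $\La_n$ to $F=\sum_{x\in\La_{2n}}((\xi\cdot x)\eta_x+\tau_xg)$. Since $D_yF=\xi\cdot y+O(1)$, letting $n\to\infty$ gives $c|\xi|^2\le\sE(\ell_\xi+\Gamma_0g)$, with $c>0$ independent of $g$. So $\DD$ is positive definite, as in \cite{SY}.

By \eqref{eq.current}, the function $\phi_t=(t^{-1}-\cL)^{-1}J_i$ minimizes $\sE(\ell_{e_i}+\Gamma_0g)+t^{-1}\|g\|_0^2$ over quasi-local $g$. Call the minimum $a_t$. Local functions are dense for this functional, so $a_t$ decreases to $\chi\DD_{ii}$. By Proposition \ref{prop.H},
\[
0\le a_{t/2}-a_t\le t^{-1}\|\phi_t\|_0^2\le Ct^{-\alpha}.
\]
Summing over dyadic times gives $a_t-\chi\DD_{ii}\le Ct^{-\alpha}$. Take $t=(L/2)^4$, and let $\psi_i$ be the function given by Proposition \ref{prop.H}. Then
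\[
\sE(X_{e_i})\le a_t+\|\phi_t-\psi_i\|_{0,+}^2\le\chi\DD_{ii}+CL^{-4\alpha}.
\]

Work in the Hilbert space defined by $\sE$. Let $X_\xi^*$ be the component of $\ell_\xi$ orthogonal to all $\Gamma_0g$ with $g$ local. By \eqref{eq.D}, $\sE(X_\xi^*,\ell_\xi)=\sE(X_\xi^*)=\chi\,\bar\xi\cdot\DD\xi$. Pythagoras' theorem and linearity give $\sE(X_\xi-X_\xi^*)\le CL^{-4\alpha}|\xi|^2$. Both estimates in \eqref{eq.corr} follow.
\end{proof}

\section{Homogenization of the semigroup}\label{sec.S}

Put
\[
\lambda_k=k\cdot\DD k,\qquad q=\max\{|k|,t^{-1/2}\}.
\]
The next statement provides the function $\varphi$ in \eqref{eq.decomp}.

\begin{proposition}\label{prop.S}
There is $\kappa\in(0,1/20]$ such that, for large $t$ and $|k|\le t^{-\gamma}$, there is a local function $\varphi$ with
\[
\|\varphi-\eb_0\|_k\le Cq^{9/10},\qquad\|(\cL+\lambda_k)\varphi\|_{k,-}\le Cq^{1+\kappa},\qquad\|u-\tilde u'\varphi\|_{k,-}\le C(u)q^{-4/5}
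\]
for every local function $u$.
\end{proposition}

To prove $\|f\|_{k,-}\lesssim M$ for a local $f$ of polynomial size and range, it suffices to show that $|\br{f,g}_k|\lesssim M\|g\|_{k,+}$ for all tempered $g$. Indeed, one can take $g=(t^{-1}-\cL)^{-1}f$.

\subsection{A Boltzmann--Gibbs estimate}

\begin{lemma}\label{lem.BG}
Let $|k|\le t^{-\gamma}$.
\begin{enumerate}
\item For fixed $\epsilon\in(0,1/2]$ and tempered $f\in\F(\La_{1/q})$, we have $\|f\|_{k,-}\lesssim q^{-1-\epsilon}\|f\|_k$.
\item If $1\le L\le q^{-1/(d+2)}$ and $f\in\F(\La_L)$, then $\|f-\tilde f'\eb_0\|_{k,-}\le CL^{3d}\|f\|_\infty\,q^{-4/5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $f$ is centered. If $q=t^{-1/2}$, then (1) is immediate from the definition. Otherwise, apply Lemma \ref{lem.loc} at scale $\lceil q^{-1-\epsilon}\rceil$, with $k'=k$. It gives
\[
|\br{f,g}_k|\lesssim\|f\|_k\|h\|_k\lesssim q^{-1-\epsilon}\|f\|_k\|g\|_{k,+}.
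\]

For (2), normalize $\|f\|_\infty=1$, and put $f_1=f-\tilde f'\eb_0$ and $M=\lceil q^{-1/(d+2)}\rceil$. By \eqref{eq.cov}, $\|f_1\|_\infty\le CL^d$. The series $\nu=\sum_{y,z}\br{f_1\eb_y\eb_z}$ converges absolutely, with $|\nu|\le CL^{3d}$. For every scale $N\ge2M$,
\[
\br{f_1}=0,\qquad\br{f_1Z_N}\approx0,\qquad\br{f_1Z_N^2}\approx\nu .
\]

Choose two cubes in $\La_M$, of side at least $M/2$ and at distance at least $M/2$ from each other. Let $\Xi$ be $(2\chi^2)^{-1}$ times the product of the averages of $\eb$ over these cubes. By \eqref{eq.cov},
\[
\br\Xi\approx0,\qquad\br{\Xi Z_N}\approx0,\qquad\br{\Xi Z_N^2}\approx1 .
\]
Lemma \ref{lem.mom} gives $\|\Xi\|\le CM^{-d}$, and then $\|\Xi\|_k\lesssim M^{-d/2}$ by \eqref{eq.L2}.

Apply Proposition \ref{prop.P} at scale $M$. The function $f_2=f_1-\nu\Xi$ satisfies $\br{f_2\bar\Psi}\approx0$. Hence
\[
|\br{f_2,g}_k|\lesssim\|f_2\|\,\|G\|\lesssim L^{3d}M^{1+d/2}\|g\|_{k,+}\lesssim L^{3d}q^{-1/2}\|g\|_{k,+}.
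\]
Since $d\geq2$, we have $M^{-d/2}\le q^{1/4}$. So (1), with $\epsilon=1/20$, gives $\|\nu\Xi\|_{k,-}\lesssim L^{3d}q^{-4/5}$. Adding the two bounds proves (2).
\end{proof}

\subsection{Two-scale expansion}

\begin{proof}[Proof of Proposition \ref{prop.S}]
Let $L=\lceil q^{-\vartheta}\rceil$. We take $\vartheta>0$ so small that every factor $L^C$ below is $O(q^{-1/10})$ and that $4L\le q^{-1/(d+2)}$. With the correctors of Corollary \ref{cor.corr}, define
\[
\xi_j=e^{ik_j}-1,\qquad\varphi=\eb_0+\xi\cdot\psi,\qquad r=\xi\cdot(J+\cL\psi).
\]
Then $\|\varphi-\eb_0\|_k\le L^Cq\le Cq^{9/10}$. The function $r\in\F(\La_L)$ is conservative. Since $\cL\eta_0=\sum_j(\tau_{-e_j}J_j-J_j)\equiv\xi\cdot J$, we have $\cL\varphi\equiv r$.

\emph{Step 1: replacement of the current.}
Apply \eqref{eq.loc2} with $k'=0$, followed by \eqref{eq.current}, \eqref{eq.corr} and \eqref{eq.loc1}. For tempered $g$, this gives
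\[
|\br{r_0^\sharp,g}_k|\lesssim|\sE(X_\xi,\Gamma_0h)|\lesssim qL^{-\alpha}\|g\|_{k,+}.
\]
By \eqref{eq.sharp}, $r-r_0^\sharp\equiv z$, where $z:=r_k^\sharp-r_0^\sharp\in\F(\La_{4L})$. The definition of $r_k^\sharp$ shows that $\|z\|_\infty\le CL|k|\,\|r\|_\infty\le L^Cq^2$. Lemma \ref{lem.BG}(2) therefore gives
\begin{equation}\label{eq.repl}
\|r-\tilde z'\eb_0\|_{k,-}\le CqL^{-\alpha}+L^Cq^{6/5}\le Cq^{1+2\kappa},\qquad2\kappa:=\min\{\vartheta\alpha,1/10\}.
\end{equation}

\emph{Step 2: identification of the coefficient.}
On the bonds $\{0,e_j\}$, the gradient of $\Gamma_k\eta_0$ equals that of $\ell_\xi$. The gradient of $\Gamma_k\varphi$ differs from that of $X_\xi$ by at most $L^Cq^2$. So \eqref{eq.ids} and \eqref{eq.corr} yield
\[
\br{r,\eb_0}_k=-\sE(\Gamma_k\varphi,\Gamma_k\eta_0)=-\chi\lambda_k+O(q^{2+2\kappa}).
\]
Now test \eqref{eq.repl} against $\eb_0$. We have $\|\eb_0\|_{k,+}\le Cq$ and $\|\eb_0\|_k^2=\chi+O(q^2)$. It follows that $\tilde z'=-\lambda_k+O(q^{2+2\kappa})$.

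\emph{Step 3: conclusion.}
Write
\[
(\cL+\lambda_k)\varphi\equiv(r-\tilde z'\eb_0)+(\tilde z'+\lambda_k)\eb_0+\lambda_k(\varphi-\eb_0).
\]
Bound the first term by \eqref{eq.repl}, and the other two by Lemma \ref{lem.BG}(1) with $\epsilon=\kappa$. This proves the second estimate. The third follows from Lemma \ref{lem.BG}(2) applied to $u$, and Lemma \ref{lem.BG}(1) applied to $\varphi-\eb_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.fourier}}
The statements on $\chi$ and $\DD$ were proved above. We may assume that $t$ is large and $\br u=0$.

\emph{Step 1: high frequencies.}
Let $|k|\ge t^{-\gamma}$. By the spectral theorem and Proposition \ref{prop.H},
\[
\|P_tu\|_k^2\le t^{-2}\|(t^{-1}-\cL)^{-1}u\|_k^2\le Ct^{-1-\alpha}.
\]
Since $e^{-t\lambda_k}=O(t^{-\infty})$, this proves \eqref{eq.fourier} for these $k$.

\emph{Step 2: low frequencies.}
Let $|k|\le t^{-\gamma}$, and use \eqref{eq.decomp}. The spectral theorem gives
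\[
\|P_t(u-\tilde u'\varphi)\|_k\le t^{-1/2}\|u-\tilde u'\varphi\|_{k,-}\le Ct^{-1/2}q^{-4/5}.
\]
Next, $(P_t-e^{-t\lambda_k})\varphi=\omega(-\cL)(\cL+\lambda_k)\varphi$, where for $y\geq0$
\[
\omega(y)=\int_0^te^{-sy-(t-s)\lambda_k}\,ds\le e^{-ty/2}\min\{t,\lambda_k^{-1}\}+e^{-t\lambda_k/2}\min\{t,y^{-1}\}.
\]
As $\lambda_k\ge c|k|^2$, we have $\sup_{y\geq0}(y+t^{-1})^{1/2}\omega(y)\le Ct^{-1/2}q^{-2}$. Hence
\[
\|(P_t-e^{-t\lambda_k})\varphi\|_k\le Ct^{-1/2}q^{-2}\|(\cL+\lambda_k)\varphi\|_{k,-}\le Ct^{-1/2}q^{-1+\kappa}.
\]
Finally, $e^{-t\lambda_k}\|\varphi-\eb_0\|_k\le Ct^{-1/2}q^{-1/10}$. The left side of \eqref{eq.fourier} is thus at most $Cq^{2\kappa}/(tq^2)$. Since $q\le t^{-\gamma}$ and $2tq^2\ge1+t|k|^2$, we obtain \eqref{eq.fourier} with $\delta=\min\{\alpha,2\kappa\gamma\}$.

\emph{Step 3: the planar case.}
Let $d=2$ and $U_t=\sum_xp_t(x)\eb_x$. By Poisson summation, $U_t\equiv(e^{-t\lambda_k}+O(e^{-ct}))\eb_0$, uniformly on $[-\pi,\pi]^2$. Integrating \eqref{eq.fourier} and using \eqref{eq.planch} gives
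\[
\|P_tu-\tilde u'U_t\|^2\le Ct^{-1-\delta}\log t .
\]
This is \eqref{eq.main2}, after decreasing $\delta$. Since $\|\eb_0\|_k^2=\chi+O(|k|^2)$, we also have
\[
\cov(U_t,\tau_xU_t)=\chi\,p_{2t}(x)+O(t^{-2}),
\]
uniformly in $x$. By reversibility, $\cov(P_{2t}u,\tau_xv)=\cov(P_tu,\tau_xP_tv)$. So \eqref{eq.main3} follows from \eqref{eq.main2} and Cauchy--Schwarz. Taking $v=u$ and $x=0$ at time $2t$ gives \eqref{eq.main1}.\qed

\section{The planar Ising model}\label{sec.I}

Theorem \ref{thm.main} follows from Theorem \ref{thm.fourier} and the next statement.

\begin{proposition}\label{prop.I}
For $d=2$, $\beta\ne\beta_c$ and $\mathsf h\in\mathbb R$, the measures $\mu^\pm_{\beta,\mathsf h}$ satisfy Hypothesis \ref{hyp.mix}.
\end{proposition}

By spin-flip symmetry, we take $\mathsf h\ge0$ and $\mu=\mu^+_{\beta,\mathsf h}$. Besides the FKG inequality and the Edwards--Sokal coupling \cite{Gr}, we use the following published results.
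\begin{enumerate}
\item[(a)] For $\beta<\beta_c$ and $\mathsf h=0$, the two-point function decays exponentially. So does the magnetization at the centre of $\La_R$ with plus boundary condition \cite{DT}.
\item[(b)] For a ferromagnetic Ising model on a finite graph, with an arbitrary site-dependent field in $[-\infty,\infty]$, consider the difference between the magnetizations at a site under plus and minus boundary conditions. This difference is largest when the field is zero \cite{DSS}.
\item[(c)] For $d=2$, $\beta>\beta_c$ and $\mathsf h=0$, Glauber dynamics in $\La_R$ with plus boundary condition has mixing time at most $R^{C(\beta)\log R}$, for $R\ge2$ \cite[Theorem 1]{LMST}.
\item[(d)] For $d=2$, if $\beta<\beta_c$, or if $\beta>\beta_c$ and $\mathsf h\ne0$, then infinite-volume Glauber dynamics converges to equilibrium exponentially fast on local functions, uniformly in the initial configuration \cite{MO,SS}.
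\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop.I}]
Let $\Delta$ be finite and $B\subset\mathbb Z^2$. Let $\nu^\eta$ be the Gibbs measure in $\Delta\setminus B$ with boundary condition $\eta$. Let $\nu^{\eta,+}$ be the one whose boundary condition is $\eta$ on $B\cap\Delta$ and fully occupied outside $\Delta$. Then $\nu^{\eta,+}$ dominates $\nu^\eta$. We claim that
\begin{equation}\label{eq.onesite}
\big\langle\nu^{\eta,+}(x\text{ occupied})-\nu^\eta(x\text{ occupied})\big\rangle\le Ce^{-cR}\qquad\text{if }x\notin B,\ \La_R(x)\subset\Delta .
\end{equation}

\emph{Step 1: proof of \eqref{eq.onesite}.}
For $\beta<\beta_c$, this follows from (a) and (b). For $\beta>\beta_c$, we use the classical screening argument; see \cite{R}.

First we show that a vacant path from a neighbour of $x$ to distance $R-1$ from $x$ has $\mu$-probability at most $Ce^{-cR}$. By monotonicity it suffices to treat $\mathsf h=0$. In the random-cluster representation, dual connections decay exponentially, by (a) at the dual temperature. Hence, outside an event of probability $Ce^{-cR}$, the annulus $\La_{R/2}(x)\setminus\La_{R/4}(x)$ contains an open circuit around $x$ that belongs to the infinite cluster. All sites of this circuit are occupied, so it blocks the path.

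Now sample a configuration from $\nu^\eta$. Let $\mathcal C$ consist of $\Delta^c$ and of the sites joined to $\Delta^c$ by a path whose sites in $\Delta$ are all vacant. Let $\bar{\mathcal C}$ be $\mathcal C$ together with its neighbours. The sites of $\bar{\mathcal C}\setminus\mathcal C$ are occupied, and the event that $\mathcal C$ equals a given set depends only on the spins in that set and its neighbours.

Given $\mathcal C$, the law in $\Delta\setminus(\bar{\mathcal C}\cup B)$ is therefore a Gibbs measure. Its boundary condition is $\eta$ on $B$ and occupied elsewhere, so it dominates the restriction of $\nu^{\eta,+}$. The difference in \eqref{eq.onesite} is thus at most $\nu^\eta(x\in\bar{\mathcal C})$. The mean of this quantity is $\mu(x\in\bar{\mathcal C})\le Ce^{-cR}$.

\emph{Step 2: proof of (M).}
Let $f\in\F(S)$ and $\Delta=S+\La_R$. A monotone coupling and \eqref{eq.onesite} give
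\[
\br{|\nu^{\eta,+}f-\nu^\eta f|}\le C|S|e^{-cR}\|f\|_\infty .
\]
Here $\nu^\eta f=A_{B\cup\Delta^c}f$, while $\nu^{\eta,+}f$ belongs to $\F(B\cap\Delta)$. Applying $A_{B\cap\Delta}$ to their difference, and using the triangle inequality, proves (M).

\emph{Step 3: proof of (G).}
Let $\eta^+(s)$ be Glauber dynamics started from the fully occupied configuration. The graphical construction is monotone, so $\eta^+(s)$ dominates both stationary copies in (G). They therefore disagree at the origin with probability at most $2(\mathbb E[\eta^+_0(s)]-\rho)$. If $\beta<\beta_c$ or $\mathsf h>0$, this is exponentially small by (d).

It remains to treat $\beta>\beta_c$ and $\mathsf h=0$. The process $\eta^+(s)$ is dominated by the dynamics in $\La_R$ with plus boundary condition, started fully occupied. Take $R=\lceil\log^2s\rceil$. By (c), the mixing time of this dynamics is at most $\sqrt s$ for large $s$. Using \eqref{eq.onesite} with $B=\emptyset$, we obtain
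\[
\mathbb E[\eta_0^+(s)]-\rho\le2^{-\lfloor\sqrt s\rfloor}+Ce^{-c\log^2s}=O(s^{-\infty}).
\]
This proves (G).
\end{proof}

\end{document}
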